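\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\s}{\sigma}
\newcommand{\de}{\delta}
\newcommand{\pa}{\partial}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\Lie}{\mathcal L}
\newcommand{\sd}{\mathsf d}
\newcommand{\ldr}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
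\numberwithin{equation}{section}

\title[Mode stability of five-dimensional Myers--Perry black holes]{Dual modes at the Cauchy horizon: Mode stability of five-dimensional Myers--Perry black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove mode stability for the linearized Einstein equations and the Maxwell equations on every subextremal five-dimensional Myers--Perry black hole: outgoing modes with non-zero frequency in the closed upper half plane are pure gauge. The proof adapts the one-sided boundary pairing of Petersen and Vasy and does not separate variables. We continue a mode holomorphically in the squared radius and follow its flux across both horizons and across the curvature singularity, around which the perturbations turn out to have no monodromy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Mode stability of subextremal Kerr black holes was proved by Whiting \cite{W89} for growing modes, and on the real axis in \cite{S15,AMPW17}. Petersen and Vasy \cite{PV26} recently derived the real axis result from a pairing of the dual mode with itself over a half-line in frequency space. Hintz \cite{H26a} has applied their method to Kerr--Newman black holes at real frequencies; see \cite{H26b} for scalar waves on Kerr--de Sitter spacetimes.

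The five-dimensional analogues of Kerr are the Myers--Perry black holes \cite{MP86}. The scalar wave equation on them is treated in \cite{CPWZ22,GG26,P26}. For the linearized Einstein equations, mode stability is known without rotation \cite{IK03}, and for some low harmonics when the two angular momenta are equal \cite{MS08}. Beyond this the evidence has been numerical, and not unanimous. Shibata and Yoshino \cite{SY10} reported a non-axisymmetric instability at rapid rotation, whereas \cite{DHS14,BFKM19} found none in five dimensions. The Maxwell equations were separated in \cite{L17}, and their non-rotating case is studied in \cite{M26}. Gravitational perturbations were separated very recently in \cite{Sa26,ZL26}. In this paper we prove mode stability for both equations in the full subextremal range, without using any of these separations.

Fix $a,b\in\R$ and $\mu>(|a|+|b|)^2$. In terms of the squared radius $x=r^2$, the metric on $\R_t\times(x_+,\infty)_x\times S^3_{\theta,\phi_1,\phi_2}$ is
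\begin{align*}
g={}&-dt^2+\frac\mu\varrho\big(dt-a\sin^2\theta\,d\phi_1-b\cos^2\theta\,d\phi_2\big)^2+\varrho\Big(\frac{dx^2}{4\Delta}+d\theta^2\Big)\\
&+(x+a^2)\sin^2\theta\,d\phi_1^2+(x+b^2)\cos^2\theta\,d\phi_2^2,
\end{align*}
where
\[
\Delta=(x+a^2)(x+b^2)-\mu x,\qquad \varrho=x+a^2\cos^2\theta+b^2\sin^2\theta .
\]
The roots $0\le x_-<x_+$ of $\Delta$ are the Cauchy horizon and the event horizon. For $H=\pm$ with $x_H>0$, set
\[
\kappa_H=\frac{\Delta'(x_H)}{\mu\sqrt{x_H}},\qquad \Omega_H=\Big(\frac a{x_H+a^2},\frac b{x_H+b^2}\Big),\qquad K=\pa_t+\Omega_H\cdot\pa_\phi .
\]
Note that $\kappa_-<0<\kappa_+$. The metric extends analytically across $x=x_H$ in the coordinates
\begin{equation}\label{eq:chart}
t_*=t+\frac{\log(x-x_H)}{2\kappa_H},\qquad \phi_*=\phi+\Omega_H\frac{\log(x-x_H)}{2\kappa_H}.
\end{equation}

\begin{definition}[Outgoing tensors]
A tensor $u$ has \emph{parameters} $(\s,k)\in\C\times\Z^2$ if $\Lie_{\pa_t}u=-i\s u$ and $\Lie_{\pa_{\phi_l}}u=ik_lu$. It is \emph{outgoing} if it is smooth up to $x=x_+$ in the coordinates \eqref{eq:chart}, and the Cartesian components of $e^{-i\s r}u$ are conormal at infinity. The latter means that they are bounded by a fixed power of $r$, together with all derivatives along $r\pa_r$ and $S^3$.
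\end{definition}

\begin{thm}[Mode stability]\label{thm:main}
Let $\mu>(|a|+|b|)^2$, $k\in\Z^2$, $\Im\s\ge0$ and $\s\neq0$. Every outgoing solution $h$ of the linearized Einstein equations with parameters $(\s,k)$ is of the form $\Lie_Vg$. Every outgoing Maxwell potential with these parameters is of the form $dV$. In both cases $V$ is outgoing.
\end{thm}

In particular, there is no linear bar mode instability in five dimensions. We make no claim about extremal black holes, and we study $\s=0$ only as far as the proof requires.

Let $\cE_0,\cE_1,\cE_2$ be the bundles of functions, one-forms and trace-free symmetric two-tensors. Let $L$ be the Lichnerowicz wave operator, which is $\nabla^c\nabla_c$ on $\cE_0$ and $\cE_1$ and
\[
(Lh)_{ab}=\nabla^c\nabla_ch_{ab}+2R_{acbd}h^{cd}
\]
on two-tensors. It commutes with the divergence and with the symmetrized trace-free gradient $\sd:\cE_{j-1}\to\cE_j$. A \emph{mode of order $j$} is an outgoing section of $\cE_j$ with $Lu=0$. A solution of $Lu=0$ is \emph{transverse} if $\dv u=0$. Transverse solutions of orders $1$ and $2$ solve the Maxwell and the linearized Einstein equations, respectively.

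\begin{thm}[The gauge-fixed version]\label{thm:gauged}
For $(\s,k)$ as in Theorem~\ref{thm:main} and $j=0,1,2$, every mode of order $j$ vanishes.
\end{thm}

This implies Theorem~\ref{thm:main}. Indeed, by Proposition~\ref{prop:Fredholm} below there is then an outgoing $V$ with $LV=-\dv(h-\frac12g\tr h)$. The trace and the trace-free part of $h+\Lie_Vg$ are modes, so they vanish. The Maxwell case is the same.

We prove Theorem~\ref{thm:gauged} by induction on $j$, reproving the known case $j=0$ on the way. Since the divergence of a mode is a mode of lower order, \emph{we may assume throughout that modes with $\s\ne0$ are transverse.}

Section~\ref{sec:Fredholm} records the Fredholm theory, and Section~\ref{sec:sketch} sketches the argument. In Sections~\ref{sec:horizon} and~\ref{sec:infinity} we compute the flux at the horizons and at infinity. The holomorphic continuation is constructed in Section~\ref{sec:continuation}, and the curvature singularity is treated in Section~\ref{sec:singularity}. Section~\ref{sec:pairing} completes the proof for real frequencies and Section~\ref{sec:growing} for growing modes. Section~\ref{sec:comparison} compares our pairing with that of \cite{PV26}.

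\section{Fredholm theory}\label{sec:Fredholm}

When varying the black hole we normalize $x_+=1$, so that the parameter space is $\{|ab|<1\}$. The inverse metric has the form
\begin{equation}\label{eq:inverse}
\varrho g^{-1}=4\Delta\pa_x^2+g_{S^3}^{-1}-\Big(\varrho+\mu+\frac{\mu^2x}\Delta\Big)\pa_t^2+\cdots,
\end{equation}
where the omitted terms are multiples of $\pa_t\pa_{\phi_l}$ and $\pa_{\phi_l}\pa_{\phi_m}$ by polynomials in $x$ divided by $\Delta$. On tensors with fixed parameters the Killing fields act algebraically. We may thus regard $\varrho L$ as an operator in $x$ and $S^3$ with principal part $4\Delta\pa_x^2+\Delta_{S^3}$.

Fix a small $\epsilon>0$ and a large $m$. On $\{x\ge1-\epsilon\}$, using \eqref{eq:chart} near the horizon, let $\mathcal X$ be the space with norm
\[
\|u\|_{\mathcal X}=\sum_{|\beta|\le m}\big\|r^{-1/2-\epsilon}(r\nabla)^\beta(e^{-i\s r}u)\big\|_{L^2}.
\]
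By a \emph{stationary mode} we mean a mode with $\s=0$ that is conormal of size $O(r^{-2})$.

\begin{prop}\label{prop:Fredholm}
Fix $k$, and let $\Im\s\ge0$.
\begin{enumerate}
\item On its domain in $\mathcal X$, the operator $L$ is Fredholm of index zero into a weighted Sobolev space in which smooth sections of compact support are dense. Its kernel consists of the modes, or of the stationary modes if $\s=0$. If $\s\ne0$ and the kernel is trivial, then $Lu=f$ has an outgoing solution for every outgoing $f$.
\item We have $\|u\|_{\mathcal X}\le C(\|Lu\|+\|u\|_{\mathcal X'})$, with $\mathcal X\subset\mathcal X'$ compact, locally uniformly in $(a,b,\s)$ and including $\s=0$. Consequently, invertibility of $L$, or of a finite rank modification, is an open condition. So is the existence of a mode with $\Im\s>0$.
\item The frequencies of modes are bounded, locally uniformly in $(a,b)$.
\end{enumerate}
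\end{prop}

\begin{proof}
These are instances of general theorems, whose hypotheses we check. The estimates for (1) and (2) are those of \cite{V13} at the horizon, and of \cite{V21a,V21b} at infinity for $\s\neq0$ and near $\s=0$, respectively. They are combined for tensor-valued operators in \cite[Theorems 4.3 and 4.4]{HHV21}. They apply because $L$ has scalar principal symbol, is elliptic in $x>x_+$ for fixed $k$, has $\kappa_+>0$, and differs from the flat operator by terms of relative order $r^{-2}$. As in \cite[Section 2]{PV26}, the index is found by deforming to the scalar operator with $a=b=0$.

For (3), energy estimates bound $\Im\s$. As $|\Re\s|\to\infty$ with $k$ fixed, only null geodesics with zero angular momenta matter. By \eqref{eq:inverse}, their radial motion is governed by $x+\mu^2x/\Delta$. On $(x_+,\infty)$ this function has positive second derivative and tends to $\infty$ at both ends. So the trapped set lies over its unique critical point and is normally hyperbolic.

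The estimate of \cite{D16} at such a set holds for systems if the skew-adjoint part of the subprincipal operator is small for some pseudodifferential inner product \cite{H17}. Here that operator is parallel transport along the geodesic. If $p$ is the momentum, transport preserves the filtration $\R p\subset p^\perp\subset T^*$ and a positive inner product on each graded piece. Rescaling the pieces therefore makes the skew-adjoint part as small as we wish. Together with the semiclassical versions of the estimates above, this gives (3).
\end{proof}

\section{A sketch of the argument}\label{sec:sketch}

Let $\s>0$, and write $\s_H=\s-k\cdot\Omega_H$, so that $\Lie_Ku=-i\s_Hu$. A mode has a conserved flux, which is positive at infinity. At the event horizon the flux is $-\s_+$ times a square. This is no contradiction in the superradiant case $\s_+<0$.

To get a second relation, we continue the mode to $\Im x>0$ and follow the flux of its boundary values along the whole real line. As $x\to-\infty$ the factor $e^{i\s\sqrt x}$ decays, so the flux is zero there. It remains zero across the curvature singularity $\varrho=0$, which is the least obvious step.

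Near a horizon, the solution is the sum of a part that is regular in \eqref{eq:chart} and a dual part that is regular in the time-reflected coordinates. Passing above the horizon multiplies their fluxes by $e^{\pm\pi\s_H/\kappa_H}$. Since $\kappa_-<0$, this forces the flux between the horizons to be non-positive. A mode has no dual part at the event horizon, so its flux in the exterior is non-positive too. It therefore does not radiate, and it vanishes by unique continuation.

\section{The flux at the horizons}\label{sec:horizon}

Let $\s$ be real. For solutions of $Lu=0$ with the same parameters, define
\[
F(u,u')=\frac1{2i}\int_{S^3}\Delta\big(\ldr{\nabla_xu,\bar u'}-\ldr{u,\nabla_x\bar u'}\big),\qquad F(u)=F(u,u),
\]
where $\ldr{\cdot,\cdot}$ is the bilinear extension of $g$. The flux $F$ is constant on every interval of real $x$ on which $\Delta\varrho\ne0$.

For transverse solutions, $F(u)$ is also the flux of the symplectic current of the Maxwell or Einstein equations, since the two currents differ by an exact form. The symplectic flux is invariant under all gauge transformations with parameters $(\s,k)$; see \cite{HW13}.

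Let $\cH=\{x=x_H\}$ in the coordinates \eqref{eq:chart}, and put $y=x-x_H$ and $\kappa=\kappa_H$. On $\cH$, the endomorphism $\nabla K$ is a boost. Its eigenvectors are $K$, a null vector $N$ with $\ldr{K,N}=-1$, and spacelike vectors $e_A$, which we give the weights $1,-1,0$. In these coordinates,
\begin{equation}\label{eq:horizon-op}
\varrho L=4\Delta'(x_H)\big(y\pa_y^2+(1+\cA)\pa_y\big)+\Delta_{S^3}+\cdots,\qquad \cA=\kappa^{-1}\nabla_K|_\cH .
\end{equation}
The omitted terms are holomorphic multiples of $y^2\pa_y^2$, of $y\pa_y$ and of first order operators on $S^3$. The endomorphism $\cA$ is diagonalizable, with eigenvalues in $-i\s_H/\kappa+\Z$. A \emph{regular formal solution} is a power series in $y$ annihilated by \eqref{eq:horizon-op}.

\begin{lemma}\label{le:formal}
Let $\s_H\ne0$. Every section $f$ of $\cE_j|_\cH$ is the boundary value of a unique regular formal solution. For $j\geq1$, there is a unique section $Y$ of $\cE_{j-1}|_\cH$ for which the boundary value $f+(K\cdot Y)_0$ gives a transverse solution. Here $(K\cdot Y)_0$ is the trace-free symmetric product. The map $f\mapsto Y$ is an analytic differential operator depending continuously on $(a,b,\s)$.
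\end{lemma}

\begin{proof}
The first claim holds because $n+\cA$ is invertible for all $n\in\Z$. As $\dv u$ is again a formal solution, it suffices to arrange $\dv u|_\cH=0$.

Filter the tensors over $\cH$ by lower bounds on the weight. Derivatives tangent to $\cH$ preserve the filtration, since they preserve $\R K$. The curvature does too, since $K$ is a multiple principal null direction. By the equation, if $u|_\cH$ has weight at least $n$, then so does $\nabla_Nu$. In
\[
\dv u=-(\nabla_Ku)(N,\cdot)-(\nabla_Nu)(K,\cdot)+\textstyle\sum_A(\nabla_Au)(e_A,\cdot),
\]
only the first term can then have weight $n-1$. For $u|_\cH=(K\cdot Y)_0$, this term is a non-zero multiple of $Y$ on each graded piece. So $Y\mapsto\dv u|_\cH$ is triangular with invertible algebraic diagonal.
\end{proof}

\begin{lemma}\label{le:sign}
Let $\s_H\ne0$. For transverse regular formal solutions,
\[
F(u)=-\s_H\cN(u)
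\]
with a non-negative quadratic form $\cN$. If $\cN(u)=0$, then $u=\sd v$ for a transverse regular formal solution $v$, or $u=0$ if $j=0$.
\end{lemma}

\begin{proof}
On $\cH$ we have $\Delta\nabla_x=\frac12\mu\sqrt{x_H}\,\nabla_K$, which settles $j=0$. For $j=1$, a gauge transformation gives $u(K)=0$ on $\cH$. For $j=2$, we use
\[
(\Lie_Vg)(K,\cdot)=d\ldr{V,K}+\iota_VdK^\flat-i\s_HV^\flat .
\]
The $K$-component is $-2(\kappa+i\s_H)\ldr{V,K}$. The $e_A$-component is $-i\s_H\ldr{V,e_A}$ plus terms in $\ldr{V,K}$. The $N$-component contains the free derivative $N\ldr{V,K}$. Hence we can choose $V$ so that $h=u+\Lie_Vg$ satisfies $h(K,\cdot)=0$ on $\cH$. The linearized Raychaudhuri equation reads $(K-\kappa)K\tr h=0$, so $\tr h=0$ on $\cH$.

In such a gauge, the $K$-component of the symplectic current is $\Im\ldr{\nabla_Kh,\bar h}=-\s_H|h|^2_\gamma$, and likewise for $j=1$. Here $\gamma$ is the metric on the sections of $\cH$. This gives the formula.

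If $\cN(u)=0$, then the pullback of $h$ to $\cH$ vanishes. The pullback depends only on $V|_\cH$ modulo $K$, so by Lemma~\ref{le:formal} we may take $V$ to be a transverse formal solution. Then $h$ is transverse with boundary value of the form $(K\cdot Y)_0$, and $h=0$ by uniqueness. The case $j=1$ is the same.
\end{proof}

\begin{lemma}[The superradiant threshold]\label{le:threshold}
If $u$ is a mode with $\s_+=0$ and $\s\neq0$, then $F(u)=0$.
\end{lemma}

\begin{proof}
The case $j=0$ is clear. Note that $k\neq0$. For $j=1$, the Maxwell constraint on $\cH$ is $\Delta_\gamma u(K)=0$. Hence $u(K)=0$, and the formula of the previous proof gives $F(u)=0$.

For $j=2$, we can still arrange $h(K,K)=0$. Then $\cH$ stays null to first order, with generator $K+Y$ for some $Y$ tangent to the sections. As $\Lie_Kh=0$, the linearized Raychaudhuri and Damour equations are
\[
\dv_\gamma Y=0,\qquad \Lie_Y\omega=d\dot\kappa-\tfrac12\dv_\gamma\Lie_Y\gamma ,
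\]
where $\omega$ is the rotation one-form and $\dot\kappa$ the variation of the surface gravity. Pair the second equation with $\bar Y$. The left side gives $\int d\omega(Y,\bar Y)$, which is imaginary, and the right side gives $\frac14\|\Lie_Y\gamma\|^2$. So $Y$ is a Killing field of $\gamma$.

We claim that $Y=0$. Otherwise the isometry group of $\gamma$ is larger than the torus, hence transitive. Then $\gamma$ is a Berger sphere, and the circles $\theta=0,\pi/2$ have equal length. Their squared lengths are $4\pi^2\mu\big(\frac{x_++b^2}{x_++a^2}\big)^{\pm1}$, so $a^2=b^2$. In that case $\Omega_+\cdot\pa_\phi$ is zero or is the Hopf field of a non-round Berger sphere, so it commutes with $Y$. This contradicts $k\cdot\Omega_+=\s\ne0$.

We can now arrange $h(K,\cdot)=0$ as before. Since $\tr h$ has mean zero, a gauge vector tangent to the sections removes it. Hence $F(u)=0$.
\end{proof}

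\section{The flux at infinity}\label{sec:infinity}

We use the following standard fact, called \emph{Killing transport}. The equation $\Lie_Vg=h$ is equivalent to a closed linear system for $V$ and $\Lambda=\frac12dV^\flat$, of the form
\begin{equation}\label{eq:transport}
\nabla V=\Lambda+\tfrac12h,\qquad \nabla\Lambda=R*V+\nabla h .
\end{equation}
If $h$ is analytic in the exterior, which is simply connected, then a local solution extends to the whole exterior. It is smooth up to $\cH$ if $h$ is.

\begin{prop}\label{prop:Rellich}
If $u\ne0$ is a mode with $\s>0$, then $F(u)>0$.
\end{prop}

\begin{proof}
The transport equations at infinity give $u\sim e^{i\s r}r^{-3/2}\sum_nr^{-n}u_n$, where $u_0$ determines all $u_n$. If $u_0=0$, then $u$ decays rapidly and vanishes near infinity by \cite[Theorem 17.2.8]{Ho85}. That theorem concerns rapidly decaying solutions of $|(\Delta_{\R^4}+\s^2)u|\le Cr^{-1}(|u|+|\nabla u|)$, and its Carleman estimate applies componentwise.

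The flux is a positive multiple of $\s\int\ldr{u_0,\bar u_0}$. Transversality says that the contraction of $u_0$ with the null covector $\ell=dr-dt$ vanishes. So $F(u)\ge0$, with equality only if $u_0=\ell\cdot v_0$ for some $v_0$. Suppose that equality holds. For $j=0$ we get $u=0$. For $j=1$, the two-form $du$ solves $L\,du=0$ with vanishing leading coefficient, so it is zero. Thus $u$ is the differential of the scalar mode $i\s^{-1}u(\pa_t)$, and $u=0$.

For $j=2$, represent $u$ by variations $\dot e$ and $\dot\varpi$ of an orthonormal coframe and its connection form. A diffeomorphism $V$ and a frame rotation $\Lambda$ change these by $\nabla V-\Lambda e$ and $\nabla\Lambda+\iota_VR$. On $T=\pa_t$ the change is
\[
(-i\s V-\Lambda T,\ -i\s\Lambda)+O(r^{-3})(V,\Lambda).
\]
This is algebraic and invertible for large $r$, so we can arrange $\dot e(T)=0=\dot\varpi(T)$ there.

Let $\dot W$ be the variation of the frame components of the curvature. Contracting the two linearized structure equations with $T$ gives
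\[
(-i\s+O(r^{-3}))\dot e=\dot\varpi T,\qquad (-i\s+O(r^{-3}))\dot\varpi=\iota_T\dot W+R*\dot e .
\]
So $\dot e$ and $\dot\varpi$ are algebraic functions of $\dot W$, with bounded coefficients. The linearization of $\Box R=R*R$ then becomes a closed equation $\Box\dot W=O(r^{-4})(\dot W,\nabla\dot W)$.

The leading coefficient of $\dot W$ is the curvature of the pure gauge plane wave $\ell\cdot v_0$, which is zero. As above, $\dot W=0$ near infinity. Hence $u=\Lie_Vg$ near infinity, and everywhere by Killing transport. Then $V$ is outgoing, $\dv V=\frac12\tr u=0$ and $LV=\dv u=0$. By induction, $V=0$.
\end{proof}

\section{Continuation to the upper half plane}\label{sec:continuation}

In this section and the next we assume
\begin{equation}\label{eq:generic}
\s>0,\qquad ab\ne0,\qquad a^2\ne b^2,\qquad \s_+\ne0,\qquad \s_-\neq0 .
\end{equation}
A \emph{dual formal solution} is the pullback of a regular one under the isometry $\iota:(t,\phi)\mapsto(-t,-\phi)$. We extend $\cN$ to these by reflection, so that their flux is $+\s_H\cN$.

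Let $u$ be a transverse solution on $x>x_+$ that satisfies the outgoing condition at infinity. Assume that it has an expansion $u\sim u^++u^-$ at $x_+$, with $u^+$ regular and $u^-$ dual.

Define $z$ by $x=z^2+\frac12(x_++x_-)+z_0^4z^{-2}$, where $4z_0^2=x_+-x_-$. The half plane $\Im x>0$ corresponds to $|z|>z_0$, $0<\arg z<\pi/2$, and the horizons are $z=z_0$ and $z=iz_0$. Since $z\pa_z=2\sqrt\Delta\,\pa_x$, we have
\begin{equation}\label{eq:z}
\varrho L=(z\pa_z)^2+\Delta_{S^3}+\text{first order terms},
\end{equation}
with coefficients that are holomorphic where $\Delta\varrho\ne0$.

On each arc $z=|z|e^{i\vartheta}$, equation \eqref{eq:z} is a wave equation on $S^3$ with time $\vartheta$. We solve it with the Cauchy data of $u$ at $\vartheta=0$. Then $\bar\pa u$ solves the same wave equation with zero data. So $u$ extends to a holomorphic $C^\infty(S^3)$-valued function on $\Im x>0$, which is still transverse. It is smooth up to the real axis for $x<x_-$, except over the interval where $\varrho$ has zeros.

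\begin{lemma}\label{le:jump}
The extension is smooth up to $(x_-,x_+)$. At each horizon it has an expansion $u^++u^-$ in $\Im x\ge0$, with transverse regular and dual parts. With $\beta=\pi\s_H/\kappa_H$, the fluxes just to the right and to the left of $x_H$ satisfy
\begin{equation}\label{eq:jump}
F_{\rm right}=e^{-\beta}F_{\rm left}+\s_H(1-e^{-2\beta})\,\cN(u^-).
\end{equation}
\end{lemma}

\begin{proof}
Let $z_H$ be $z_0$ or $iz_0$, so that $y\sim(z-z_H)^2$. In the trivialization \eqref{eq:horizon-op}, the only unbounded term of \eqref{eq:z} is a multiple of $(z-z_H)^{-1}(1+2\cA)\pa_z$. Differentiate along $S^3$ with a connection that preserves the eigenspaces of $\cA$. The energy estimate then shows that every Sobolev norm grows along an arc by at most a constant times
\[
\exp\Big(C\int\frac{|dz|}{|z-z_H|}\Big),
\]
with $C$ independent of the order of the norm.

At $x_+$, subtract the expansion truncated at a high order. The remainder is $O(|z-z_0|^M)$ on the real axis, and it solves the equation up to such an error, with $M$ as large as we wish. The arcs move away from $z_0$, so for $M>C$ the bound persists along them. This gives the expansion at $x_+$ and smoothness up to $|z|=z_0$.

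Following the arcs on towards $iz_0$ gives $u=O(|y|^{-C})$ at $x_-$, with all derivatives along $y\pa_y$ and $S^3$. By \eqref{eq:horizon-op}, $y\pa_y(y\pa_y+\cA)u$ decays one order faster than $u$. Integrating repeatedly yields an expansion with exponents in $\Z$ and in $i\s_H/\kappa+\Z$, possibly with logarithms. The two classes solve the equation and the transversality condition separately. As $n+\cA$ is invertible, the first class is a power series. The same reasoning in the reflected coordinates applies to the second.

The cross term $F(u^+,u^-)$ is constant and has no constant term in its expansion, so it vanishes. Hence $F_{\rm right}=\s_H(\cN(u^-)-\cN(u^+))$. On the left, $\log y=\log|y|+i\pi$. By \eqref{eq:chart}, $u^\pm$ is there $e^{\pm\beta/2}$ times its smooth extension along the real axis. So $F_{\rm left}=\s_H(e^{-\beta}\cN(u^-)-e^{\beta}\cN(u^+))$, and \eqref{eq:jump} follows.
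\end{proof}

\begin{lemma}\label{le:minus}
The flux of $u$ vanishes for $x<-\max(a^2,b^2)$.
\end{lemma}

\begin{proof}
The Cartesian components of $v=z^{3/2}u$ satisfy
\[
v''+\s^2v+z^{-2}\Delta_{S^3}v=O(|z|^{-2})(v,v',z^{-1}\nabla v).
\]
Let $G=\Im\int_{S^3}\bar v\cdot v'$, using the Euclidean inner product on components. Put $E=\|v\|^2+\|v'\|^2+|z|^{-2}\|\nabla v\|^2$. Along a curve $z(\tau)$ with $|\dot z|\sim1$,
\begin{equation}\label{eq:G}
\dot G=-\Im\dot z\,\big(\|v'\|^2+\s^2\|v\|^2\big)+\Im(\dot z/z^2)\,\|\nabla v\|^2+O(|z|^{-2})E .
\end{equation}

Take $z=\tau+i(Y+\log(1+\tau))$, with $\tau\ge0$ and $Y$ large. Then $\Im\dot z\ge c|z|^{-1}$ and $\Im(\dot z/z^2)\le-c|z|^{-3}$, so $G$ decreases. Energies grow along arcs at the rate $O(|z|)$, hence only polynomially between the real axis and this curve. So the outgoing expansion of $v$ remains valid on the curve, and $G\to0$ because $e^{i\s z}\to0$. Therefore $G(iY)\ge0$ for all large $Y$.

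On the imaginary axis, \eqref{eq:G} gives $\dot G\le-cE$, so $E$ is integrable there. The flux is constant and bounded by $CE$, so it vanishes.
\end{proof}

\section{The curvature singularity}\label{sec:singularity}

Under \eqref{eq:generic}, the set $\Sigma=\{\varrho=0\}$ is an analytic three-sphere in $\{x<0\}$. The coefficients of $L$ have poles on it.

\begin{prop}\label{prop:fold}
The solution $u$ extends to a single-valued holomorphic tensor on a complex neighborhood of $\Sigma$, minus $\{\varrho=0\}$. Its flux is the same on both sides of $\Sigma$.
\end{prop}

Near $\Sigma$ the metric resembles the product of a line with a folded hyperk\"ahler metric in the sense of Hitchin \cite{Hi16}: only one chirality of the connection is singular. This guides the computation.

\subsection{The operator near the singularity}
We work away from the axes, in the coordinates of \cite{CLP06}:
\begin{gather*}
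p^2=-x,\qquad q^2=a^2\cos^2\theta+b^2\sin^2\theta,\qquad t=\psi_0+(a^2+b^2)\psi_1+a^2b^2\psi_2,\\
\phi_1=a(\psi_1+b^2\psi_2),\qquad \phi_2=b(\psi_1+a^2\psi_2).
\end{gather*}
Put $\de=p-q$, $s=p+q$, $U=s\de=-\varrho$ and $w=\sqrt U$. Put also
\[
X(p)=\mu+(p^2-a^2)(p^2-b^2)p^{-2},\qquad P^2=X(p),\qquad Q^2=\mu-X(q).
\]
On $\Sigma=\{\de=0\}$ we have $P^2+Q^2=\mu$ and $2PP'=-2QQ'=X'$. We replace $g$ by $-g$, which has the orthonormal coframe
\begin{gather*}
e^1=\frac wPdp,\quad e^2=\frac Pw(d\psi_0+q^2d\psi_1),\quad e^3=\frac wQdq,\quad e^4=\frac Qw(d\psi_0+p^2d\psi_1),\\
e^5=\frac{ab}{pq}\big(d\psi_0+(p^2+q^2)d\psi_1+p^2q^2d\psi_2\big).
\end{gather*}
With $\Theta(p)=p^2\pa_{\psi_0}-\pa_{\psi_1}+p^{-2}\pa_{\psi_2}$, the fields $E_a=we_a$ are
\[
E_1=P\pa_p,\quad E_2=\frac{\Theta(p)}P,\quad E_3=Q\pa_q,\quad E_4=-\frac{\Theta(q)}Q,\quad E_5=\frac w{abpq}\pa_{\psi_2}.
\]
On $u$, the fields $E_2,E_4,E_5$ act by multiplication, and $PE_2+QE_4=O(\de)$.

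Let $M_{bc}$ be the matrix with entry $1$ at $(b,c)$ and $-1$ at $(c,b)$, acting on tensors as a derivation. For $\xi\in\C^4$ put $M(\xi)=\sum\xi_bM_{b5}$. Define
\begin{align*}
I_1&=M_{13}+M_{24},&I_2&=M_{14}+M_{32},&I_3&=M_{12}-M_{34},\\
J_1&=M_{13}-M_{24},&J_2&=M_{14}-M_{32},&J_3&=M_{12}+M_{34}.
\end{align*}
On $\C^4$ these are two commuting triples of quaternion units, with $I_1I_2=I_3$ and $J_2J_1=J_3$. The structure equations give $\nabla_{E_a}=E_a+\Gamma_a$, where, with $C=ab/(p^2q)$ and $C'=ab/(pq^2)$,
\begin{align*}
\Gamma_1&=-\tfrac Q2\big(\tfrac{I_1}\de-\tfrac{J_1}s\big)-wCM_{25},\qquad
\Gamma_3=-\tfrac P2\big(\tfrac{I_1}\de+\tfrac{J_1}s\big)-wC'M_{45},\\
\Gamma_2&=-P'M_{12}+\tfrac P2\big(\tfrac{I_3}\de+\tfrac{J_3}s\big)+\tfrac Q2\big(\tfrac{I_2}\de+\tfrac{J_2}s\big)+wCM_{15},\\
\Gamma_4&=-Q'M_{34}+\tfrac Q2\big(\tfrac{I_3}\de+\tfrac{J_3}s\big)-\tfrac P2\big(\tfrac{I_2}\de+\tfrac{J_2}s\big)+wC'M_{35},\\
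\Gamma_5&=-M(\xi)+w(CM_{12}+C'M_{34}),\qquad \xi=(P/p,0,Q/q,0).
\end{align*}
With $d_1=P'+P/p$, $d_3=Q'+Q/q$ and the other $d_a$ zero,
\begin{equation}\label{eq:UL}
UL=\sum_a(E_a+\Gamma_a+d_a)(E_a+\Gamma_a)+U\mathcal R .
\end{equation}
The curvature, computed in \cite{HHOY07}, gives
\[
U\mathcal R=\frac\mu{2\de^2}(I_1^2+I_2^2-2I_3^2)+\frac\mu{2s^2}(J_1^2+J_2^2-2J_3^2)+\frac\mu U(\cM-I_3J_3),
\]
where $\cM=M_{15}^2+M_{25}^2-M_{35}^2-M_{45}^2$.

Let $n=(E_a\de)_{a\le4}=(P,0,-Q,0)$ and $(\epsilon_i)=(1,1,-1)$. The residue of $\Gamma_a$ is
\begin{equation}\label{eq:residue}
\Gamma_a^{\rm res}=\tfrac12\textstyle\sum_i\epsilon_i(I_in)_aI_i .
\end{equation}
Assign the weight $1$ to $\de$ and $-1$ to $\pa_\de$. The leading part of \eqref{eq:UL} is then
\[
\mu\big(\pa_\de^2+\tfrac34\de^{-2}\cC\big),\qquad \cC=I_1^2+I_2^2-I_3^2 .
\]
The eigenspaces $\mathsf V_c$ of $\cC$ and their indicial roots are as follows, where we view two-tensors as matrices.
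\[
\begin{array}{c|c|c|c}
c&j=1&j=2&\text{roots}\\\hline
-1&\C^4&\C^4\cdot e_5&-\frac12,\ \frac32\\
0&\C e_5&\operatorname{span}\{I_1J_l,\ I_2J_l,\ 1_{\C^4}-4e_5e_5\}&0,\ 1\\
-8&0&\operatorname{span}\{I_3J_l\}&-2,\ 3
\end{array}
\]
The terms of \eqref{eq:UL} of integer weight preserve $\mathsf V_{-1}$ and $\mathsf V_0\oplus\mathsf V_{-8}$. Those of half-integer weight exchange these two spaces, and lie at least $\frac32$ above the leading part. The frame changes sign with $w$. So a formal solution is single-valued as a tensor exactly if it contains no logarithms.

\subsection{The absence of logarithms}

\begin{lemma}\label{le:nolog}
For $j=1$, formal solutions contain no logarithms, and their coefficient of $\de^{-1/2}$ is arbitrary. For $j=2$, a formal solution without a $\de^{-2}$ term contains no logarithms below the order $\de^3$.
\end{lemma}

\begin{proof}
Such a series starts with free coefficients at the orders $\de^{-1/2}$ and $\de^0$. We must show that they produce no obstruction in $\mathsf V_0$ at the order $\de^1$, nor in $\mathsf V_{-1}$ at the order $\de^{3/2}$.

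\emph{From $\de^0$ to $\de^1$.} Terms that are odd in $(I_1,I_2)$ map $\mathsf V_0$ to $\mathsf V_{-8}$ and can be dropped. The remaining coefficient of $\de^{-1}$ in \eqref{eq:UL} is
\begin{multline*}
\tfrac{X'}4(I_1^2+I_2^2+I_3^2)+\big(\tfrac\mu{2s}I_3J_3-\tfrac{X'}2I_3^2\big)+\tfrac\mu s(\cM-I_3J_3)\\
=\tfrac{X'}4\cC+\tfrac\mu s\big(\cM-\tfrac12I_3J_3\big).
\end{multline*}
The three terms on the left come from $\sum(\Gamma_a^{\rm res})^2$, from the cross terms in $\sum\Gamma_a^2$, and from the curvature. Let $\mathsf e=\operatorname{diag}(1,1,-1,-1)$. On a matrix $h$ that anticommutes with $I_3$, the operator $\cM$ acts as $-(\mathsf eh+h\mathsf e)$, and $I_3J_3$ acts as twice this. Also, $\cM e_5=0$ and $\cM(1_{\C^4}-4e_5e_5)=-10\,\mathsf e\in\mathsf V_{-8}$, while $I_3$ annihilates both elements. So there is no obstruction.

\emph{From $\de^{-1/2}$ to $\de^1$, and from $\de^0$ to $\de^{3/2}$.} On $\Sigma$, the coefficient of $w$ in $\Gamma_a$, $a\le4$, is $CM(J_3e_a)$. Put $\nu=J_3n$, and note that $[I_i,M(\nu)]=M(I_i\nu)$. By \eqref{eq:residue}, the lowest half-integer term of \eqref{eq:UL} acts on $\de^\lambda$ as $Cw\de^{\lambda-1}$ times
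\[
(2\lambda+\tfrac12)M(\nu)+\tfrac12\textstyle\sum_i\epsilon_i\{I_i,M(I_i\nu)\}=(2\lambda+\tfrac12)M(\nu)+\tfrac12[\cC,M(\nu)] .
\]
Its block $\mathsf V_{-1}\to\mathsf V_0$ vanishes for $\lambda=-\frac12$, and its block $\mathsf V_0\to\mathsf V_{-1}$ vanishes for $\lambda=0$.

\emph{From $\de^{-1/2}$ to $\de^{3/2}$.} Only the block $L_{-1}$ of $UL$ on $\mathsf V_{-1}\cong\C^4$ matters, and only modulo matrices of size $O(\de)$. We write $\equiv$ for equality modulo these, and we factor $L_{-1}$. Let $\alpha=1$ for $j=1$ and $\alpha=3$ for $j=2$. On $\mathsf V_{-1}$,
\[
M(\xi)^2=-\alpha\xi\xi^T-\tfrac14(\alpha-1)^2|\xi|^2,\qquad U\mathcal R=(\alpha-1)\tfrac\mu UI_3J_3 .
\]

Now let $\nabla$ be the connection of $g_4=\sum_{a\le4}(e^a)^2$, obtained by deleting the terms $M_{b5}$ from $\Gamma_1,\dots,\Gamma_4$. Identify $\C^4$ with the complex quaternions, so that the $I_i$ act on the left, and put $\gamma(\eta)V=\bar\eta V$. Then
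\[
\gamma(I_i\eta)I_i=\gamma(\eta),\qquad \gamma(\eta)^T\gamma(\eta')=\ldr{\eta,\eta'}-\textstyle\sum_i\ldr{I_i\eta,\eta'}I_i .
\]
Let $D=\sum\gamma(e_a)\nabla_a$, and let $D^*$ be its transpose for the volume form of $g_4$. The Weitzenb\"ock formula gives $D^*D=\nabla^*\nabla+\mu U^{-2}I_3J_3+O(1)$. Here the bounded terms arise from $C$ and $C'$. Since $\xi=w\nabla\log(pq)$ and $U\Box_{g_4}\log(pq)\equiv-|\xi|^2$, we obtain
\begin{gather*}
(pq)^{1/2}L_{-1}(pq)^{-1/2}\equiv-UD^*D-\tfrac{\alpha^2}4|\xi|^2-\tfrac\alpha2\mathcal V,\\
\mathcal V=2\xi\xi^T-|\xi|^2-\tfrac{2\mu}UI_3J_3 .
\end{gather*}

Put $Z=w^{-1}J_3\xi$ and $B=\gamma(Z)J_3$, so that $UB^*B=|\xi|^2$. We claim that $U(D^*B+B^*D)\equiv\mathcal V$. We have $D^*B+B^*D=-J_3T_1-T_2$, where
\[
T_1=2\nabla_Z+\textstyle\sum_a\gamma(e_a)^T\gamma(\nabla_aZ),\qquad T_2=\sum_a\gamma(e_a)^T\gamma(Z)\nabla_aJ_3 .
\]
Write $wZ=(0,z_2,0,z_4)$, with $z_2=-P/p$ and $z_4=-Q/q$. Then $z_2E_2+z_4E_4\equiv0$, and
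\begin{gather*}
U\textstyle\sum_a\gamma(e_a)^T\gamma(\nabla_aZ)=\big((Pz_2)'-(Qz_4)'-\tfrac2\de(Pz_2+Qz_4)\big)I_3,\\
(w\nabla_aJ_3)_a=s^{-1}(QJ_2,\,-QJ_1,\,-PJ_2,\,PJ_1).
\end{gather*}
Inserting these and $\Gamma_2,\Gamma_4$ gives
\begin{align*}
UT_1&\equiv\tfrac{2\mu}UI_3+\tfrac1{2p^2}\big((P^2-Q^2)I_3+2PQI_2-\mu J_3\big),\\
UT_2&\equiv\tfrac1{2p^2}\big(\mu I_1J_1+(P^2-Q^2)I_2J_2-2PQI_3J_2\big).
\end{align*}
On the other hand,
\begin{multline*}
2\xi\xi^T-|\xi|^2\equiv-\tfrac1{2p^2}\big(\mu+\mu I_1J_1+(P^2-Q^2)(I_2J_2+I_3J_3)\\
+2PQ(I_2J_3-I_3J_2)\big).
\end{multline*}
This proves the claim. With $D_\alpha=D+\frac\alpha2B$, we conclude that
\[
(pq)^{1/2}L_{-1}(pq)^{-1/2}\equiv-UD_\alpha^*D_\alpha .
\]

By \eqref{eq:residue}, $\sum\gamma(e_a)\Gamma_a^{\rm res}=\frac12\gamma(n)$. So the poles cancel in $UD_\alpha w^{-1}$. This is therefore a holomorphic first order system, and $\Sigma$ is non-characteristic for it. By the Cauchy--Kovalevskaya theorem, $D_\alpha$ annihilates $w^{-1}V$ for a holomorphic $V$ with arbitrary values on $\Sigma$. Hence the last obstruction vanishes.
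\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fold}]
For $j=0$, the operator $\varrho L$ has no poles, so the first two steps below suffice. Near a point of $\Sigma$, use as coordinates $\varrho$ and analytic coordinates $\omega\in\R^3$ on the sphere. The principal part of $\varrho L$ is holomorphic and is elliptic on the real domain.

We know $u$ for $\Im\varrho>0$ and real $\omega$. Deform the manifold $\{\Im\varrho=\epsilon\}$ by adding to $\omega$ a small, compactly supported imaginary displacement. The deformed manifolds avoid $\varrho=0$, and the operator is elliptic on them for displacements of a size independent of $\epsilon$. Solutions continue holomorphically along such families \cite[Lemma 3.1]{SZ91}. So $u$ extends to $\{|\varrho|<c,\ \Im\varrho>0,\ |\omega|<c\}$.

The vector $\mathbf u=(u/\varrho,\pa_\varrho u,\pa_\omega u)$ solves a system $\pa_\varrho\mathbf u=\sum B_i\pa_{\omega_i}\mathbf u+A\mathbf u$, in which only $A$ has poles. By the method of majorants, $\mathbf u$ continues along every short path avoiding $\varrho=0$. It does so on a polydisc in $\omega$ that depends only on the $B_i$, and it grows by at most
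\begin{equation}\label{eq:majorant}
C\exp\Big(C\int\sup_\omega|A|\,|d\varrho|\Big).
\end{equation}
Let $u'$ be the change of $u$ along a loop around $\varrho=0$. It is a transverse solution. By analyticity, it suffices to show that $u'=0$ away from the axes.

There $|A|\le C/|\de|$ in the frame $e^a$. By \eqref{eq:majorant}, $u$ has polynomial growth, so it is asymptotic to a formal solution. Again by \eqref{eq:majorant}, a solution that vanishes to infinite order is zero. For $j=1$, Lemma~\ref{le:nolog} now gives $u'=0$.

For $j=2$, let $v=\de^{-1/2}V+\cdots$ be a formal solution of order $1$. By \eqref{eq:residue}, the leading term of $\sd v$ is
\[
-\tfrac12w^{-1}\de^{-3/2}\,(1-I_1\otimes I_1)(1-I_2\otimes I_2)(n\cdot V).
\]
This is a non-zero multiple of the projection of $n\cdot V$ to $\mathsf V_{-8}$. Every element of $\mathsf V_{-8}$ arises in this way, since the vectors $I_3J_ln$ are linearly independent. So we can remove the $\de^{-2}$ term of $u$ by subtracting a single-valued formal solution $\sd v$.

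Lemma~\ref{le:nolog} then gives $u'=\de^3H+\cdots$ with $H\in\mathsf V_{-8}$. By \eqref{eq:residue}, $w\dv u'=5\de^2Hn+\cdots$. Hence $H=0$, and so $u'=0$.

Finally, $\bar u$ also extends from the real domain to a single-valued holomorphic tensor. The flux is then the integral of a closed holomorphic form over a sphere $\{\varrho=\text{const}\}$. We can move this sphere from one side of $\Sigma$ to the other.
\end{proof}

\section{The boundary pairing}\label{sec:pairing}

\begin{prop}[The one-sided pairing]\label{prop:pairing}
Assume \eqref{eq:generic}, and let $u$ be as in Section~\ref{sec:continuation}, with dual part $u^-$ at $x_+$. Then its flux in the exterior satisfies
\[
F(u)\le\s_+\big(1-e^{-2\pi\s_+/\kappa_+}\big)\,\cN(u^-).
\]
\end{prop}

\begin{proof}
By Lemma~\ref{le:minus} and Proposition~\ref{prop:fold}, the flux vanishes just to the left of $x_-$. As $\kappa_-<0$, the last term of \eqref{eq:jump} is non-positive at $x_-$. So the flux on $(x_-,x_+)$ is non-positive. Now apply \eqref{eq:jump} at $x_+$.
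\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauged} for real $\s$]
By complex conjugation we may take $\s>0$. Suppose that the modes have a basis $u_1,\dots,u_d$ with $d\geq1$. By Proposition~\ref{prop:Rellich}, $F$ is positive definite on their span. By Lemma~\ref{le:threshold}, $\s_+\ne0$. Under \eqref{eq:generic}, Proposition~\ref{prop:pairing} with $u^-=0$ is already a contradiction. We reach the remaining parameters by approximation.

The \emph{dual modes} $u_i^\dagger=\iota^*\bar u_i$ have the parameters $(\s,k)$. They are of dual type at $x_+$ and incoming at infinity, and $F$ is negative definite on their span. By Lemma~\ref{le:formal}, their expansions at $x_+$ deform continuously to transverse dual formal solutions for nearby $(a,b,\s)$. Let $w_i$ be Borel sums of these, supported near $x_+$. Then $Lw_i$ and $\dv w_i$ vanish to infinite order at $x_+$. The operator
\begin{equation}\label{eq:Grushin}
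(u,c)\mapsto Lu+\textstyle\sum_ic_iLw_i,\qquad u\in\mathcal X,\ c\in\C^d,
\end{equation}
has index $d$.

At the original parameters, every element of its kernel has $c=0$. To see this, pair the solution $u+\sum c_iw_i$ with $u_l^\dagger$. The flux is zero at infinity, and it is $F(\sum c_iu_i^\dagger,u_l^\dagger)$ at the horizon.

Now take parameters satisfying \eqref{eq:generic} that converge to the original ones, and normalized elements $(u,c)$ of the kernels of \eqref{eq:Grushin}. By Proposition~\ref{prop:Fredholm}(2), a subsequence converges to $(u_\infty,0)$, where $u_\infty$ is a non-zero mode. The divergence of $u+\sum c_iw_i$ is a mode of lower order, so it vanishes. Proposition~\ref{prop:pairing} thus bounds the flux of $u+\sum c_iw_i$ above by $C|c|^2$. In the limit $F(u_\infty)\le0$, a contradiction.
\end{proof}

\section{Growing modes}\label{sec:growing}

We use continuity in $(a,b)$, as in \cite{H26b}. The remaining work is to prevent modes from emerging at $\s=0$. Fix $k$, and call $(a,b)$ \emph{admissible} if $k=0$, or $a=b=0$, or $k\cdot\Omega_+\ne0$.

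We quote two results for $a=b=0$. First, growing modes of the linearized Einstein equations are pure gauge \cite{KI03,IK03}. Second, regular decaying stationary perturbations are, up to gauge, variations of the mass and the angular momenta \cite{IK03}, \cite[Proposition 1]{K04}. The corresponding statements for scalar and Maxwell fields follow from the positivity of the energy.

\subsection{Stationary solutions}
The \emph{charges} of a stationary solution are its electric charge if $j=1$. If $j=2$, they are the variations of the ADM mass, center of mass and angular momentum.

\begin{prop}\label{prop:stationary}
Let $(a,b)$ be admissible. Then stationary scalar modes vanish. Let $u$ solve the Maxwell or the linearized Einstein equations with parameters $(0,k)$ and vanishing charges. Assume that $u$ is smooth up to the horizon and conormal of size $O(r^{-2})$. If $k\neq0$, assume also that $u$ is a transverse mode. Then $u=dV$ or $u=\Lie_Vg$, where $V=O(r^{-1})$ has parameters $(0,k)$ and is smooth up to the horizon.
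\end{prop}

\begin{proof}
We first show that $u$ is pure gauge, and then that $V$ can be chosen to decay.

\emph{The case $k\cdot\Omega_+\ne0$.} The flux vanishes at infinity, so $\cN(u)=0$. By Lemma~\ref{le:sign}, $u$ is formally pure gauge at $\cH$, or formally zero if $j=0$. Modes are analytic across $\cH$ by \cite{PV23}. Integrate $dV=u$, or \eqref{eq:transport}, along $\pa_x$, starting from the data of the formal gauge vector. The resulting $V$ is analytic, and its equation holds to infinite order at $\cH$. Hence it holds everywhere.

In the other two cases, scalar modes vanish by integration by parts.

\emph{The case $a=b=0$, $k\neq0$.} In the proof of Lemma~\ref{le:threshold}, $Y$ is now a rotation and $\dot\kappa=0$. After subtracting a variation of the angular momentum and a gauge term, $u$ therefore extends smoothly to the bifurcation sphere, and the quoted results apply. Decay excludes gauge vectors that are linear in $t$.

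\emph{The case $k=0$.} We linearize the uniqueness proof of \cite{MI04}. Consider first a metric perturbation $h$. The usual argument for the integrability of the planes orthogonal to the three Killing fields linearizes. So the mixed part of $h$ is pure gauge in the open exterior, and we may ignore it.

With $\tau=\log(z/z_0)$, the orbit space is the half-strip $\tau\ge0$, $0\le\theta\le\pi/2$, with metric $\varrho(d\tau^2+d\theta^2)$. As in the proof of Lemma~\ref{le:threshold}, we arrange $h(K,K)=0$ on $\cH$. Then $\dv_\gamma Y=0$ gives $Y^\theta=0$. The variation of the conformal structure therefore extends smoothly, by reflection, to the cylinder $\R\times\R/\pi\Z$. It is $O(e^{-2|\tau|})$.

To remove this variation by a gauge vector we solve a $\bar\pa$-equation on the cylinder. By Fourier series in $\theta$, there is a solution of size $O(e^{-(2-\epsilon)|\tau|})$ with the reflection symmetries, provided that one integral vanishes. For a variation $\dot g$ of the Myers--Perry family, this integral is a non-zero multiple of $\dot z_0$. Take $\dot g$ to vary $\mu$ while fixing the angular momenta, which are proportional to $\mu a$ and $\mu b$. Then $\dot z_0>0$, since
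\[
16z_0^4=(\mu-(a+b)^2)(\mu-(a-b)^2).
\]
So, after subtracting some $c\dot g$ and a gauge term, $h$ fixes the conformal structure and is $O(r^{-2+\epsilon})$.

The volume element of the orbits is $W=z_0^2\sinh2\tau\sin2\theta$. Its variation is harmonic, vanishes on the boundary of the half-strip, and is $o(W)$ at infinity. Hence it is zero.

Let $\lambda_{il}=g(\pa_{\phi_i},\pa_{\phi_l})$, and let $\chi_i$ be the twist potentials. They form an axisymmetric harmonic map from $\R^3$ minus an axis, with cylindrical radius $W$, to $SL(3,\R)/SO(3)$ \cite{Ma79}. Its variation is now a Jacobi field. The target has non-positive curvature, so the squared norm of this field is subharmonic. That squared norm is comparable to
\[
|\lambda^{-1}\dot\lambda|^2+\lambda^{il}\dot\chi_i\overline{\dot\chi_l}/\det\lambda .
\]
As the angular momenta do not vary, we can take $\dot\chi=0$ on both axes. Smoothness of $h$ gives $\dot\chi_i=O(|\pa_{\phi_i}|^2\det\lambda)$ at the axis of $\pa_{\phi_i}$, and $\dot\chi_i=O(\det\lambda)$ at the other axis. So the norm is bounded, and it tends to zero at infinity. A line in $\R^3$ has zero capacity, so the Jacobi field vanishes.

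The other metric functions are determined by quadrature and decay, so their variations vanish too. Thus $u-c\dot g$ is pure gauge, and $c=0$ because the mass does not vary. By Killing transport, $V$ is smooth at the axes and at the horizon.

A Maxwell field gives in the same way a Jacobi field of the harmonic map to $G_{2(2)}/SO(4)$ of minimal supergravity \cite{TYI09}. Put $\alpha_i=u(\pa_{\phi_i})$ and $d\psi=\iota_{\pa_{\phi_1}}\iota_{\pa_{\phi_2}}{*du}$. The squared norm is comparable to $\lambda^{il}\alpha_i\bar\alpha_l+|\psi|^2/\det\lambda$. As the charge vanishes, we can take $\psi=0$ on both axes. The same argument then gives $du=0$.

\emph{Decay of $V$.} For $j=1$, subtract a constant. For $j=2$, integrating \eqref{eq:transport} gives $V=V_\infty+O(r^{-1})$, where $V_\infty$ is a translation or a spatial rotation of Minkowski space. If $V_\infty$ is a Killing field of $g$, we subtract it. This covers $k=0$, and rotations when $a=b=0$.

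A spatial translation changes the center of mass, since $\mu>0$, so it is excluded. There remain rotations with $|k_1|=|k_2|=1$ and $k\cdot\Omega_+\ne0$. Such a rotation changes the angular momentum by a non-zero multiple of $k_1a+k_2b$. Since
\[
\mu\,k\cdot\Omega_+=(k_1a+k_2b)(1+k_1k_2ab),
\]
these are excluded as well.
\end{proof}

\subsection{The continuity argument}

\begin{lemma}\label{le:zero}
Let $u_n\neq0$ be modes of order $j$ with $\Im\s_n>0$, for parameters converging to an admissible $(a,b)$. Then $\s_n\not\to0$.
\end{lemma}

\begin{proof}
Suppose that $\s_n\to0$. For $j=0$, Proposition~\ref{prop:Fredholm}(2) gives a non-zero stationary mode in the limit, which is impossible. We write the rest for $j=2$. The case $j=1$ is the same with $d$ in place of $V\mapsto\Lie_Vg$.

Let $\mathcal Z$ be the space of stationary modes of order $j-1$ at $(a,b)$. If $k\ne0$, then $\mathcal Z=0$ by Proposition~\ref{prop:stationary}. In general, choose a complement $\mathcal F$ to the range of $L$ on $\cE_{j-1}$ at $\s=0$, consisting of smooth sections of compact support. No non-zero element of $\mathcal Z$ is a Killing field. So there is a compactly supported linear map $\ell$, with values in $\C^{\dim\mathcal Z}$, for which $V\mapsto\ell(\Lie_Vg)$ is bijective on $\mathcal Z$.

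By Proposition~\ref{prop:Fredholm}(2), for large $n$ we can solve
\[
LV_n\in\mathcal F,\qquad \ell(\Lie_{V_n}g)=\ell(u_n)
\]
at the frequency $\s_n$. Put $h_n=u_n-\Lie_{V_n}g$. It is non-zero, since otherwise $V_n$ would be a growing mode of lower order. Normalize $\|h_n\|_{\mathcal X}=1$. The gauge term $\dv(h_n-\frac12g\tr h_n)$ lies in $\mathcal F$ and determines $Lh_n$. By Proposition~\ref{prop:Fredholm}(2), a subsequence converges to a stationary solution $h\ne0$ of the linearized Einstein equations. It is $O(r^{-2})$, its gauge term lies in $\mathcal F$, and $\ell(h)=0$.

We claim that the charges of $h$ vanish. For $j=1$, the charge of every growing mode is zero. For $j=2$, use the Cartesian coordinates $\sqrt{x+a^2}\sin\theta\,e^{i\phi_1}$ and $\sqrt{x+b^2}\cos\theta\,e^{i\phi_2}$. Pair the linearized constraints for $h_n$ on $\{t=0,\ r>R\}$ with a constant or linear lapse, or with a rotation as shift. The adjoint constraint operator maps these to $O(r^{-3})$.

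As $h_n$ decays exponentially, integration by parts bounds the charge integral over $r=R$ by
\[
C\int_{r>R}r^{-3}(|h_n|+|\nabla h_n|)\le CR^{-1/2+\epsilon}.
\]
Letting $n\to\infty$ and then $R\to\infty$ proves the claim.

By Proposition~\ref{prop:stationary}, $h=\Lie_Vg$ with $V$ decaying. Then $LV$ lies both in $\mathcal F$ and in the range of $L$, so $V\in\mathcal Z$. Finally, $\ell(h)=0$ gives $V=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauged} for $\Im\s>0$]
Let $\mathcal U$ be the set of $(a,b)$ for which there is a growing mode of order $j$ with the given $k$. It is open by Proposition~\ref{prop:Fredholm}(2). It does not contain $(0,0)$. Indeed, a growing mode there is pure gauge, and its gauge vector is a mode of lower order.

Suppose that points of $\mathcal U$ converge to an admissible point. By Proposition~\ref{prop:Fredholm}(3), a subsequence of the frequencies converges. The limit is non-zero by Lemma~\ref{le:zero}, and it is the frequency of a mode by Proposition~\ref{prop:Fredholm}(2). It is not real by Section~\ref{sec:pairing}. So $\mathcal U$ is open and closed within the admissible set.

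Write $a=\tan\frac{A+B}2$ and $b=\tan\frac{A-B}2$ with $|A|,|B|<\pi/2$. Then $(\tan A,\tan B)\in\R^2$ are global coordinates on $\{|ab|<1\}$, and
\[
2k\cdot\Omega_+=\cos A\cos B\,\big((k_1+k_2)\tan A+(k_1-k_2)\tan B\big).
\]
In these coordinates the admissible set is dense and star-shaped about the origin. Hence $\mathcal U$ does not meet it, and being open, $\mathcal U$ is empty.
\end{proof}

\section{A comparison with the pairing in frequency space}\label{sec:comparison}

In \cite[Proposition 7.1 and Remark 7.2]{PV26}, the two ends of the frequency axis contribute to the pairing with opposite signs and with the weights $e^{\pm\pi\s_+/\kappa_+}$. Keeping only one end is what defeats superradiance. Those weights are the factors $e^{\pm\beta}$ of Lemma~\ref{le:jump}. This is natural, since restricting a Fourier transform to a half-line produces a function that is holomorphic in a half plane.

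The Teukolsky operator is polynomial in $r$ after conjugation, so the restriction can be made directly in frequency space. The tensor operator $L$ has poles along $\Sigma$, so we work with the holomorphic function instead. Proposition~\ref{prop:fold} is the price for doing so.

Continuation around a horizon goes back to Damour and Ruffini \cite{DR76}. Radial monodromy was used for the asymptotics of quasinormal frequencies by Motl and Neitzke \cite{MN03}. The positivity in Lemma~\ref{le:sign} is that of Hollands and Wald \cite{HW13}.

\end{document}
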